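\documentclass[11pt]{article}

\usepackage{amsmath,amssymb}

\newtheorem{prelem}{{\bf Theorem}}
\renewcommand{\theprelem}{\Alph{prelem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remarka}[theorem]{Remark}
\newenvironment{remark}{\begin{remarka}\rm}{\hfill\rule{2mm}{2mm}\end{remarka}}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill\rule{2mm}{2mm}\medskip}

\def\Ex {{\bf E}}
\def\Pr {{\rm Pr}}
\def\Var {{\bf Var}}
\def\cF {{\cal F}}

\title{\bf Fourier concentration and influences of DNF formulas of nearly polynomial read}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\tableofcontents

\begin{abstract}
Mansour conjectured that, for every fixed $\epsilon>0$, all but
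$\epsilon$ of the Fourier weight of a DNF formula with $s$ terms lies on
$s^{O(1)}$ coefficients. This is a central special case of the Fourier
entropy-influence conjecture. Lecomte and Tan proved it for formulas in
which every variable occurs in at most $k$ terms, with $k$ up to about
$\log\log s$.

We prove it for all $k\le s^{1/\log\log s}$, by showing that
$s^{O(1)}k^{O(\log\log k)}$ coefficients always suffice. Extending this
range to $k=s^{\omega(1/\log\log s)}$ would improve Mansour's bound
$s^{O(\log\log s)}$ for arbitrary formulas. The factor $s^{O(1)}$ can be
replaced with $2^{O(I_f)}$, where $I_f$ is the total influence, as the
entropy-influence conjecture predicts.

These results follow from one theorem, whose hypothesis concerns only
the way in which the terms meet small sets of variables. It also covers
random formulas. The conjecture for arbitrary formulas remains open.
\end{abstract}

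\noindent {{\sc AMS Subject Classification:} \quad 06E30 - 68Q32}
\newline
{{\sc Keywords:} influence, Boolean function, DNF formula, Fourier
concentration, random restriction.}

\section{Introduction}

A basic aim of the theory of influences is to describe the Boolean
functions whose total influence $I_f$ is small. When $I_f$ is bounded by
a constant there are by now good answers. On the uniform cube such a
function is close to a junta~\cite{Fri98}. Over general product spaces
juntas have to be replaced with shallow decision trees~\cite{Hat09} or
with pseudo-juntas~\cite{Hat12}, depending on the notion of influence.
Monotone functions on the biased cube are close to DNF formulas of
bounded width~\cite{LM26,FM26}. The bounds in all these theorems are
exponential in $I_f$ or worse, so they give no information once $I_f$ is
a large multiple of $\log n$. This is precisely the range that contains
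the DNF formulas of polynomial size.

The description that is expected to hold in this range is the Fourier
entropy-influence conjecture of Friedgut and Kalai~\cite{FK96}. It
implies that all but $\epsilon$ of the Fourier weight of
$f:\{0,1\}^n\to\{0,1\}$ lies on $2^{O(I_f/\epsilon)}$ coefficients. In
the rest of this introduction $\epsilon$ is fixed. Kelman, Kindler,
Lifshitz, Minzer and Safra~\cite{KKLMS} proved the bound
$2^{O(I_f\log (2+I_f))}$. A DNF formula with $s$ terms has $I_f=O(\log
s)$, so for such a formula $s^{O(1)}$ coefficients should suffice. This
had already been conjectured by Mansour~\cite{Man94}, who proved the bound
$s^{O(\log\log s)}$~\cite{Man95}. His bound is still the best one known
for arbitrary formulas.

Much of the progress on Mansour's conjecture has been measured by the
\emph{read} $k$ of the formula, the largest number of terms that contain
the same variable. Klivans, Lee and Wan~\cite{KLW} proved the conjecture
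for constant $k$, and also for random formulas. Servedio and
Tan~\cite{ST19} obtained the bound $s^{O(k^{3/2})}$. Lecomte and
Tan~\cite{LT21} improved this to $s^{O(\log\log k)}$, and proved the
conjecture for $k$ up to $\tilde\Theta(\log\log s)$. In a different
direction, Paraashar and Saurabh~\cite{PS26} recently bounded the Fourier
entropy of formulas in which no input satisfies two terms.

In this article we prove the bound
$$s^{O(1)}\cdot k^{O(\log\log k)}.$$
Thus Mansour's conjecture holds for all $k\le s^{1/\log\log s}$. Unless
Mansour's general bound is improved, this is as far as one can go in
terms of the read (Section~\ref{sec:range}). We also prove the bound
$2^{O(I_f)}k^{O(\log\log k)}$, which does not refer to the size or the
width of the formula. Both results, as well as the result on random
formulas, are derived from Theorem~\ref{thm:main}. We do not prove
Mansour's conjecture or the entropy-influence conjecture in general.

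The proof has three steps. First, a restriction that leaves a constant
fraction of the variables free can only hide a number of coefficients
that is exponential in the degree. Second, under such a restriction the
formula breaks into blocks on disjoint sets of variables, and in each
block every term lies inside one set of size $O(\log s)$, apart from
$O(\log k+\log\log s)$ of its variables. Third, a suitable moment of the
Fourier coefficients is multiplicative over the blocks, and is at most
$1$ for each of them. Mansour's theorem is applied only to the few
exceptional variables of the terms, and that is why its logarithmic loss
affects $k$ and not $s$.

\section{Definitions and known facts}

\subsection{Notation}
Logarithms are to base $2$, and $[n]=\{1,\ldots,n\}$. The cube
$\{0,1\}^n$ carries the uniform measure. The letter $C$ and the constants
in $O(\cdot)$ are universal, while the constants in $O_\delta(\cdot)$ may
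depend on $\delta$.

\subsection{Fourier-Walsh expansion}
Every $f:\{0,1\}^n\to\mathbb{R}$ can be written as
$f=\sum_{S\subseteq[n]}\widehat f(S)\chi_S$, where
$\chi_S(x)=(-1)^{\sum_{i\in S}x_i}$. We say that $f$ is
\emph{$\epsilon$-concentrated} on a family $\cF$ of sets if
$$\sum_{S\notin\cF}\widehat f(S)^2\le\epsilon .$$
If $|\cF|\le M$, we also say that $f$ is $\epsilon$-concentrated on $M$
coefficients. We will use two trivial observations. If $f$ takes values
in $\{0,1\}$ and $\Pr[f=0]\le\epsilon$, then $f$ is
$\epsilon$-concentrated on $\{\emptyset\}$. If $g$ is
$\epsilon/4$-concentrated on $\cF$ and $\|f-g\|_2^2\le\epsilon/4$, then
$f$ is $\epsilon$-concentrated on $\cF$.

For $0<\gamma<1$ put
$$\Lambda_\gamma(f)=\sum_{S}|\widehat f(S)|^{2-\gamma}.$$
If $f$ and $g$ depend on disjoint sets of variables, then
$\Lambda_\gamma(fg)=\Lambda_\gamma(f)\Lambda_\gamma(g)$. Moreover for
every $\sigma>0$,
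\begin{equation}\label{eq:small}
\sum_{S:|\widehat f(S)|\le\sigma}\widehat f(S)^2\le
\sigma^\gamma\Lambda_\gamma(f).
\end{equation}

For $A\subseteq[n]$ and $z\in\{0,1\}^{[n]\setminus A}$, let
$f_{A,z}:\{0,1\}^A\to\mathbb{R}$ be the \emph{restriction} of $f$ in which
the variables outside $A$ are fixed according to $z$. For $T\subseteq A$,
\begin{equation}\label{eq:restriction}
\widehat{f_{A,z}}(T)=\sum_{R\subseteq[n]\setminus A}\widehat f(T\cup R)\chi_R(z).
\end{equation}
We need one case of the hypercontractive inequality.

\begin{prelem}[Bonami~\cite{Bon70}]\label{thm:bonami}
If $g:\{0,1\}^n\to\mathbb{R}$ has degree at most $d$, then
$\|g\|_4^2\le3^d\|g\|_2^2$.
\end{prelem}

\subsection{Influences}
The influence of the $i$-th variable on $f:\{0,1\}^n\to\{0,1\}$ is the
probability that flipping $x_i$ changes $f(x)$. The total influence $I_f$
is the sum of these $n$ numbers. It satisfies $\Var[f]\le I_f$.

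\begin{prelem}[Friedgut~\cite{Fri98}]\label{thm:friedgut}
Let $f:\{0,1\}^n\to\{0,1\}$ and $\eta>0$. There is a function
$g:\{0,1\}^n\to\{0,1\}$ that depends on at most $e^{CI_f/\eta}$ variables
and satisfies $\Pr[f\ne g]\le\eta$.
\end{prelem}

\subsection{DNF formulas}
A \emph{term} is a conjunction of literals on distinct variables, and its
\emph{width} is the number of these variables. A \emph{DNF} is a
disjunction $f=T_1\vee\cdots\vee T_s$ of terms. We denote by
$B_j\subseteq[n]$ the set of variables of $T_j$, and we identify the
formula with the $\{0,1\}$-valued function that it computes. The
\emph{width} of $f$ is $\max_j|B_j|$, and its \emph{read} is
$\max_i|\{j:i\in B_j\}|$.

Part (i) of the next theorem is due to H{\aa}stad~\cite{Has86} and Linial,
Mansour and Nisan~\cite{LMN}, in the form given by Mansour. Part (ii) is
due to Mansour~\cite{Man95}. Both are proved in~\cite[Section~4.4]{OD14}.

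\begin{prelem}\label{thm:mansour}
There is a constant $C_0\ge1$ such that for every $v\ge2$, every DNF $g$
of width at most $v$, and every $0<\eta\le1/2$,
\begin{itemize}
\item[{\bf (i)}] $g$ is $\eta$-concentrated on the sets of size at most
$C_0v\log(1/\eta)$;
\item[{\bf (ii)}] $g$ is $\eta$-concentrated on $2^{M(v)\log(1/\eta)}$
coefficients, where $M(v)=C_0v\log v$.
\end{itemize}
\end{prelem}

\begin{conjecture}[Mansour~\cite{Man94}]\label{conj:mansour}
For $s\ge2$ and $0<\epsilon\le1/2$, every DNF with $s$ terms is
$\epsilon$-concentrated on $s^{O(\log(1/\epsilon))}$ coefficients.
\end{conjecture}

\section{Main Results}

\subsection{Concentration for formulas of small load}

Our hypothesis limits the number of terms that meet a small set of
variables. A term that has many variables outside the set is counted with
a small weight.

\begin{definition}
Let $f=T_1\vee\cdots\vee T_s$ and $0<\delta\le1$. The
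\emph{$\delta$-load} of a set $U\subseteq[n]$ is
$$\sum_{j:\,B_j\cap U\ne\emptyset}2^{-(1-\delta)|B_j\setminus U|}.$$
\end{definition}

The $1$-load of $U$ is the number of terms that meet $U$, so in a formula
of read $k$ it is at most $k|U|$. As $\delta$ tends to $0$, the load
decreases to the expected number of terms that meet $U$ and whose literals
outside $U$ are all satisfied by a random input.

\begin{theorem}\label{thm:main}
Let $0<\delta\le1$, let $w\ge2$ be an integer, and let $K\ge4$. Let $f$ be
a DNF of width at most $w$ in which every set of at most $30w/\delta$
variables has $\delta$-load at most $K$. Then for every
$2^{-w}\le\epsilon\le1/2$, the function $f$ is $\epsilon$-concentrated on
$$2^{O_\delta\left((w+\log K\,\log\log K)\log(1/\epsilon)\right)}$$
coefficients.
\end{theorem}

The next three subsections contain the three ingredients of the proof.
They are combined in Section~\ref{sec:proof}.

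\subsection{From restrictions to the whole function}

The first lemma is not specific to DNF formulas. The idea of splitting
the variables into parts, and of using hypercontractivity to compare the
coefficients of a function with those of its restrictions, is taken
from~\cite{KKLMS}. There it is applied recursively. We apply it only once,
with a bounded number of parts, and so no logarithm is lost.

\begin{lemma}\label{lem:glue}
Let $F:\{0,1\}^n\to\{0,1\}$ satisfy $\sum_{|S|>d}\widehat F(S)^2\le\eta$,
where $\eta>0$. Let $A_1,\ldots,A_q$ be a partition of $[n]$, let
$\sigma>0$, and put
$$\eta_i=\Ex_z\sum_{T:\,|\widehat{F_{A_i,z}}(T)|\le\sigma}\widehat{F_{A_i,z}}(T)^2 .$$
Then $F$ is $(4q\eta+\sum_i\eta_i)$-concentrated on
$\left(3^d/(\eta\sigma)\right)^{2q}$ coefficients.
\end{lemma}

\begin{proof}
Put $\tau=(\eta\sigma/3^d)^2$. Fix $i$, and for $T\subseteq A_i$ let
$g_T(z)=\widehat{F_{A_i,z}}(T)$. By (\ref{eq:restriction}),
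$$\|g_T\|_2^2=\sum_{S:\,S\cap A_i=T}\widehat F(S)^2 .$$
These numbers sum to at most $1$, so the family
${\cal T}_i=\{T:\|g_T\|_2^2>\tau\}$ has at most $1/\tau$ members. Let
$h_T$ be the part of $g_T$ of degree at most $d$. Again by
(\ref{eq:restriction}), we have $\sum_T\|g_T-h_T\|_2^2\le\eta$.

Suppose that $T\notin{\cal T}_i$. The event $E_T=\{|g_T|>\sigma\}$ has
probability at most $\tau/\sigma^2$. The Cauchy--Schwarz inequality and
Theorem~\ref{thm:bonami} give
$$\Ex[h_T^21_{E_T}]\le\|h_T\|_4^2\,\Pr[E_T]^{1/2}
\le3^d\|g_T\|_2^2\frac{\sqrt\tau}{\sigma}=\eta\|g_T\|_2^2 .$$
Consequently
$$\sum_{S:\,S\cap A_i\notin{\cal T}_i}\widehat F(S)^2
=\sum_{T\notin{\cal T}_i}\Ex[g_T^2]
\le\eta_i+\sum_{T\notin{\cal T}_i}\left(2\|g_T-h_T\|_2^2+2\Ex[h_T^21_{E_T}]\right)
\le\eta_i+4\eta .$$
At most $\tau^{-q}$ sets $S$ satisfy $S\cap A_i\in{\cal T}_i$ for every
$i$. Summing the last inequality over $i$ bounds the weight of all the
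other sets.
\end{proof}

\subsection{Disjunctions of independent blocks}

Call a DNF an \emph{$(m,v)$-block} if there is a set $U$ of at most $m$
variables such that every term has at most $v$ variables outside $U$. Call
a DNF \emph{$(m,v)$-split} if it is a disjunction of $(m,v)$-blocks on
pairwise disjoint sets of variables. The number of blocks is not
restricted, and most of them may be satisfied with very small
probability. Therefore we first put Mansour's theorem in a form in which
the bound is proportional to this probability.

\begin{lemma}\label{lem:relative}
Let $g$ be a DNF of width at most $v$, where $v\ge2$, and let
$0<\gamma\le1/(2M(v))$. Then $\Lambda_\gamma(g)\le150\,\Ex[g]$.
\end{lemma}

\begin{proof}
Write $M=M(v)$ and $\tau_i=2^{-Mi}$. For $i\ge1$,
Theorem~\ref{thm:mansour}(ii) with $\eta=2^{-i}$ shows that
$$\sum_{S:\,|\widehat g(S)|\le\tau_i}\widehat g(S)^2\le2^{-i}+2^{Mi}\tau_i^2\le2^{1-i}.$$
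The bound $2^{1-i}$ is trivially valid for $i=0$ too. Grouping the nonzero
coefficients according to the interval $(\tau_{i+1},\tau_i]$ that contains
their absolute value, we get
\begin{equation}\label{eq:ten}
\Lambda_\gamma(g)\le\sum_{i\ge0}2^{(i+1)/2}\,2^{1-i}\le10 .
\end{equation}

Let $\mu=\Ex[g]$. The lemma is trivial if $\mu=0$, and it follows from
(\ref{eq:ten}) if $\mu\ge1/2$. Otherwise let $G$ be the disjunction of
$N=\lfloor1/\mu\rfloor\ge1/(2\mu)$ copies of $g$ on disjoint sets of
variables. For $S\ne\emptyset$, the coefficient of $G$ at each of the $N$
copies of $S$ equals $(1-\mu)^{N-1}\widehat g(S)$, and
$(1-\mu)^{N-1}\ge1/e$. Since $G$ has width at most $v$, we may apply
(\ref{eq:ten}) to it, and obtain
$$Ne^{-2}\sum_{S\ne\emptyset}|\widehat g(S)|^{2-\gamma}\le10 .$$
Hence $\Lambda_\gamma(g)\le20e^2\mu+\mu^{2-\gamma}\le150\mu$.
\end{proof}

\begin{lemma}\label{lem:split}
Let $m\ge1$ and $v\ge2$, and put $\gamma=\frac{1}{15(m+2M(v))}$. If $f$ is
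$(m,v)$-split, then $\Lambda_\gamma(1-f)\le1$.
\end{lemma}

\begin{proof}
The function $1-f$ is the product of $1-Y$ over the blocks $Y$. So it
suffices to prove $\Lambda_\gamma(1-Y)\le1$ for a single block.

Let $U$ be the set in the definition of the block, let $\pi=\Ex[Y]$, and
put $\gamma_0=15\gamma$ and $r=2-\gamma_0$. Fixing the variables in $U$
according to $y\in\{0,1\}^U$ leaves a DNF $Y_y$ of width at most $v$. For
$S$ disjoint from $U$, H\"older's inequality and Parseval's identity give
\begin{eqnarray*}
\sum_{R\subseteq U}|\widehat Y(R\cup S)|^r
&\le&2^{\gamma_0|U|/2}\Big(2^{-|U|}\sum_y\widehat{Y_y}(S)^2\Big)^{r/2}\\
&\le&2^{\gamma_0|U|/2}\,2^{-r|U|/2}\sum_y|\widehat{Y_y}(S)|^r
\;=\;2^{\gamma_0|U|}\,\Ex_y|\widehat{Y_y}(S)|^r .
\end{eqnarray*}
We have $\gamma_0|U|\le1$ and $\gamma_0\le1/(2M(v))$. Summing over $S$ and
using Lemma~\ref{lem:relative}, we find that
$\Lambda_{\gamma_0}(Y)\le300\pi$.

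On the other hand $\sum_{S\ne\emptyset}\widehat Y(S)^2=\pi(1-\pi)$. Since
$2-\gamma=\frac{14}{15}\cdot2+\frac1{15}r$ and $300^{1/15}\le3/2$, another
application of H\"older's inequality yields
$$\sum_{S\ne\emptyset}|\widehat Y(S)|^{2-\gamma}
\le\big(\pi(1-\pi)\big)^{14/15}(300\pi)^{1/15}\le\frac32\pi(1-\pi)^{14/15}.$$
Finally $\gamma\le1/15$, and so
$$\Lambda_\gamma(1-Y)\le(1-\pi)^{2-\gamma}+\frac32\pi(1-\pi)^{14/15}
\le(1-\pi)^{14/15}\Big(1+\frac\pi2\Big)\le e^{-14\pi/15+\pi/2}\le1 .$$
\end{proof}

\subsection{Random restrictions split the formula}

We now show that a formula of small load becomes split under a mild random
restriction. The use of a random partial assignment to break a system of
constraints into small components goes back to Beck's work on the local
lemma~\cite{Bec91}. In our situation a component can contain very many
terms, because terms that almost coincide tend to survive together. What
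we control instead is a set of variables that almost contains each of
them.

\begin{lemma}\label{lem:shatter}
Let $f$, $\delta$, $w$ and $K$ be as in Theorem~\ref{thm:main}. Assume in
addition that
$$w\ge4,\qquad\max(w,16)\le K\le2^w,\qquad\Pr[f=0]>2^{-w}.$$
Put $m=30w/\delta$ and $q=\lceil4/\delta\rceil$. Let $A$ contain each
variable independently with probability $1/q$, and let
$z\in\{0,1\}^{[n]\setminus A}$ be uniform. There is an integer
$2\le v=O_\delta(\log K)$, depending only on $\delta$ and $K$, such that
$f_{A,z}$ is $(m,v)$-split with probability at least $1-2^{-2w}$.
\end{lemma}

\begin{proof}
Define
$$\ell=\Big\lceil\frac{8\log K}{\delta}\Big\rceil,\qquad
L=\Big\lceil\frac{12\ell}{\delta}\Big\rceil,\qquad
L'=\Big\lceil\frac{32L}{\delta}\Big\rceil,\qquad v=L'+\ell .$$
Call a term \emph{narrow} if its width is at most $L$, and \emph{wide}
otherwise. Widths and the sets $B_j$ always refer to the original formula.

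\medskip
\noindent\emph{The number of terms.} For $t\le w$, let $s_t$ be the number
of terms of width at most $t$. The bound on the load of a single variable
shows that every variable lies in at most $K2^t$ of these terms. Hence we
can greedily choose at least $s_t/(tK2^t)$ of them on pairwise disjoint
sets of variables, which gives
$$2^{-w}<\Pr[f=0]\le\exp\Big(-\frac{s_t}{tK4^t}\Big).$$
Thus $s_t\le w^2K4^t\le K^34^t$. In particular
\begin{equation}\label{eq:count}
s\le2^{5w},\qquad\mbox{and there are at most $K^34^L$ narrow terms.}
\end{equation}

\noindent\emph{Chains.} Let $U\subseteq[n]$. We say that $T_j$ is
\emph{near} $U$ if $B_j$ meets $U$ and $|B_j\setminus U|\le\ell$. We say
that $T_j$ \emph{extends} $U$ if one of the following holds:
\begin{itemize}
\item[(a)] $B_j$ meets $U$ and $|B_j\setminus U|>\ell$;
\item[(b)] $T_j$ is wide, $B_j$ is disjoint from $U$, and $T_j$ shares a
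variable with some term that is near $U$.
\end{itemize}
Put $\alpha=2^{-(1-\delta)}2^{-\delta/4}<1$. We claim that whenever
$|U|\le m$,
\begin{equation}\label{eq:step}
\sum_{j:\,T_j\ {\rm extends}\ U}\alpha^{|B_j\setminus U|}\le\frac12 .
\end{equation}
The terms of type (a) contribute at most $2^{-\delta\ell/4}K\le1/K\le1/4$.
To treat type (b), note that every term near $U$ contributes at least
$2^{-\ell}$ to the load of $U$, so there are at most $K2^\ell$ such terms.
If $T_{j'}$ is one of them, then $|B_{j'}|\le w\le m$. The bound on the
load of $B_{j'}$ shows that the sum of $\alpha^{|B_j|}$ over the wide terms
meeting $B_{j'}$ is at most $2^{-\delta L/4}K$. So the terms of type (b)
contribute at most $K^22^{\ell-\delta L/4}\le K^22^{-2\ell}\le1/4$. This
proves (\ref{eq:step}).

A \emph{chain} is a sequence $c=(T_{j_1},\ldots,T_{j_r})$, $r\ge1$, such
that $T_{j_{t+1}}$ extends $U_t=B_{j_1}\cup\cdots\cup B_{j_t}$ for every
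$t<r$. We write $U(c)=U_r$. The chain is \emph{short} if $|U_t|\le m$ for
every $t<r$. Applying (\ref{eq:step}) at each step, and summing over $r$,
we obtain for every $j$
\begin{equation}\label{eq:chains}
\sum_{c\ {\rm short,\ starting\ at}\ T_j}\alpha^{|U(c)|}\le2\alpha^{|B_j|}.
\end{equation}

These notions do not depend on the restriction. Now call a term
\emph{alive} if $z$ falsifies none of its literals, and call a chain alive
if all its terms are. A given literal escapes being falsified with
probability
$$\beta=\frac12\Big(1+\frac1q\Big)\le\frac12\Big(1+\frac\delta4\Big)
\le2^{-1+\delta/2}=2^{-\delta/4}\alpha ,$$
independently for literals on distinct variables. Therefore a chain $c$ is
alive with probability at most $\beta^{|U(c)|}$. For chains whose sets
$U(c)$ are pairwise disjoint, these events are independent.

\medskip
\noindent\emph{Clusters.} Join two alive wide terms if they share a
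variable, and call the connected components of this graph
\emph{clusters}. A cluster is \emph{attached} if one of its terms shares a
variable with a narrow term.

To every cluster $Q$ we assign a chain $c_Q$ of terms of $Q$, such that
every term of $Q$ is near $U(c_Q)$. Start at any term of $Q$; if $Q$ is
attached, start at a term that meets a narrow term. Suppose that $U_t$ has
been constructed and that some term of $Q$ is not near $U_t$. The starting
term is near $U_t$ and $Q$ is connected. So $Q$ contains a term that is not
near $U_t$ but shares a variable with a term near $U_t$. It extends $U_t$,
by (a) if it meets $U_t$ and by (b) if it does not, and we append it to the
chain. The sets $U_t$ increase strictly, so the procedure stops.

Let $E_1$ be the event that $|U(c_Q)|>m$ for some cluster $Q$. In this case
an initial segment $c$ of $c_Q$ is short, alive, and has $|U(c)|>m$. By
(\ref{eq:count}) and (\ref{eq:chains}),
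\begin{equation}\label{eq:E1}
\Pr[E_1]\le2s\,2^{-\delta m/4}\le2^{1-5w/2}.
\end{equation}

Call an attached cluster $Q$ \emph{large} if $|U(c_Q)|>L'$, and let $U^*$
be the union of $U(c_Q)$ over the large attached clusters. Let $E_2$ be the
event that $E_1$ does not occur and $|U^*|>m$. Denote by ${\cal C}$ the set
of all chains $c$ that start at a term meeting a narrow term and satisfy
$L'<|U(c)|\le m$. By (\ref{eq:count}) and the bound on the load, the sum of
$\alpha^{|B_j|}$ over the possible starting terms is at most $K^44^L$. So
(\ref{eq:chains}) gives
$$\sum_{c\in{\cal C}}(2^{\delta/8}\beta)^{|U(c)|}
\le2^{-\delta L'/8}\cdot2K^44^L\le2K^42^{-2L}\le1 .$$
If $E_1$ does not occur, the chains of the large attached clusters are
alive members of ${\cal C}$, and their sets $U(c)$ partition $U^*$. Summing
over all subfamilies of ${\cal C}$ with pairwise disjoint sets $U(c)$, we
get
$$\Ex\Big[2^{\delta|U^*|/8}\,1_{E_1^c}\Big]
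\le\prod_{c\in{\cal C}}\Big(1+(2^{\delta/8}\beta)^{|U(c)|}\Big)\le e .$$
By Markov's inequality $\Pr[E_2]\le e\,2^{-15w/4}$. Together with
(\ref{eq:E1}) and $w\ge4$, this shows that $\Pr[E_1\cup E_2]\le2^{-2w}$.

\medskip
\noindent\emph{The blocks.} Suppose that neither $E_1$ nor $E_2$ occurs.
The function $f_{A,z}$ is the disjunction of the restrictions of the alive
terms. Put all alive narrow terms and all attached clusters into one group,
and let every other cluster be a group by itself. Distinct groups share no
variable.

An unattached cluster $Q$ is an $(m,v)$-block, with the set $U(c_Q)$. The
remaining group is an $(m,v)$-block with the set $U^*$. Indeed, a narrow
term has width at most $L\le v$. A term of an attached cluster that is not
large has width at most $L'+\ell=v$. A term of a large attached cluster has
at most $\ell$ variables outside $U^*$. Fixing the variables outside $A$
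preserves all of this, so $f_{A,z}$ is $(m,v)$-split.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $q=\lceil4/\delta\rceil$. If $K>2^w$, or if $w$ is bounded in terms of
$\delta$, then the theorem follows from Theorem~\ref{thm:mansour}(ii). So
assume that $K\le2^w$, $w\ge4$ and $2^w\ge2q$. Replacing $K$ with
$\max(K,w,16)$ increases $\log K\log\log K$ by $O(w)$, so we may assume
that $K\ge\max(w,16)$. We may also assume that
$\Pr[f=0]>\epsilon\ge2^{-w}$, since otherwise one coefficient suffices.
Thus Lemma~\ref{lem:shatter} applies. Take $m$ and $v$ from that lemma and
$\gamma$ from Lemma~\ref{lem:split}, so that
$$1/\gamma=O_\delta(w+\log K\log\log K).$$

Let $F=1-f$, and put
$$\eta=\frac{\epsilon}{10q},\qquad d=C_0w\log(1/\eta),\qquad\sigma=\eta^{1/\gamma}.$$
By Theorem~\ref{thm:mansour}(i), $\sum_{|S|>d}\widehat F(S)^2\le\eta$.
Assign every variable independently and uniformly to one of the parts
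$A_1,\ldots,A_q$, and define $\eta_i$ as in Lemma~\ref{lem:glue}. Each
$A_i$ is distributed as the set $A$ in Lemma~\ref{lem:shatter}. When
$f_{A_i,z}$ is $(m,v)$-split, Lemma~\ref{lem:split} and (\ref{eq:small})
show that the sum in the definition of $\eta_i$ is at most
$\sigma^\gamma=\eta$. In any case this sum is at most $1$. Hence
$\Ex[\eta_i]\le\eta+2^{-2w}$, and there is a partition for which
$$4q\eta+\sum_{i=1}^q\eta_i\le5q\eta+q2^{-2w}\le\frac\epsilon2+\frac{2^{-w}}2\le\epsilon .$$
By Lemma~\ref{lem:glue}, $F$ is $\epsilon$-concentrated on a family $\cF$
with
$$\log|\cF|\le2q\Big(d\log3+\Big(1+\frac1\gamma\Big)\log\frac1\eta\Big)
=O_\delta\big((w+\log K\log\log K)\log(1/\epsilon)\big).$$
Then $f$ is $\epsilon$-concentrated on $\cF\cup\{\emptyset\}$.
\hfill\rule{2mm}{2mm}

\subsection{Mansour's conjecture for formulas of small read and for random formulas}

Let $f$ have width at most $w$ and read at most $k$, where $k\ge4$.
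Theorem~\ref{thm:main} applies with $\delta=1$ and
$K=30wk\le\max(30w,k)^2$. It shows that for $2^{-w}\le\epsilon\le1/2$, the
function $f$ is $\epsilon$-concentrated on
\begin{equation}\label{eq:read}
2^{O\left((w+\log k\,\log\log k)\log(1/\epsilon)\right)}
\end{equation}
coefficients. In terms of the number of terms this reads as follows.

\begin{theorem}\label{thm:read}
Let $s\ge2$, $k\ge4$ and $0<\epsilon\le1/2$. Every DNF with $s$ terms and
read at most $k$ is $\epsilon$-concentrated on
$$\Big(\frac s\epsilon\cdot k^{\log\log k}\Big)^{O(\log(1/\epsilon))}$$
coefficients. In particular, if $s\ge16$, $k\le s^{1/\log\log s}$ and
$\epsilon\ge1/s$, then it is $\epsilon$-concentrated on
$s^{O(\log(1/\epsilon))}$ coefficients, as Conjecture~\ref{conj:mansour}
asserts.
\end{theorem}

\begin{proof}
Put $w=\lceil\log(4s/\epsilon)\rceil$. Deleting the terms of width greater
than $w$ changes the function on a set of measure at most
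$s2^{-w}\le\epsilon/4$. Apply (\ref{eq:read}) to the remaining formula,
with error $\epsilon/4\ge2^{-w}$. For the last assertion, note that
$k\le s^{1/\log\log s}$ implies $k^{\log\log k}\le s$.
\end{proof}

\begin{remark}
Gopalan, Kalai and Klivans~\cite{GKK} showed that concentration on
polynomially many coefficients yields a polynomial-time agnostic learning
algorithm, with membership queries, under the uniform distribution. So by
Theorem~\ref{thm:read}, formulas with $n^{O(1)}$ terms and read
$n^{O(1/\log\log n)}$ can be learned in this model in polynomial time, to
any fixed accuracy.
\end{remark}

Smaller values of $\delta$ allow formulas whose read is a power of $s$,
provided that their terms are well spread. For example, we recover the
concentration bound of Klivans, Lee and Wan~\cite{KLW} for random formulas.
Here only the sets of variables need to be random, and the signs of the
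literals may be chosen afterwards by an adversary.

\begin{corollary}
Fix $c\ge1$, and let $4\le s\le n^c$ and $w=\lceil\log s\rceil$. Choose
$B_1,\ldots,B_s$ independently and uniformly among the $w$-element subsets
of $[n]$. Suppose that $s\ge n$. Then with probability $1-o(1)$ as
$n\to\infty$, every DNF with these sets of variables is
$\epsilon$-concentrated on $s^{O_c(\log(1/\epsilon))}$ coefficients for
every $1/s\le\epsilon\le1/2$.
\end{corollary}

\begin{proof}
Put $\delta=1/(2c)$ and $m=30w/\delta$, and fix $U$ with $|U|\le m$. The
$\delta$-load $X$ of $U$ is a sum of $s$ independent random variables with
values in $[0,1]$. For large $n$,
$$\Ex[X]\le s\,2^{-(1-\delta)w}\sum_{a\ge1}2^a\binom wa\Big(\frac mn\Big)^a
\le\sqrt n\,\big(e^{2wm/n}-1\big)\le1 .$$
Hence $\Ex[e^X]\le e^{e-1}$ and $\Pr[X>\log^3n]\le e^{2-\log^3n}$. There
are only $2^{O_c(\log^2n)}$ sets $U$. So with probability $1-o(1)$,
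Theorem~\ref{thm:main} applies with $K=\log^3n$.
\end{proof}

\subsection{Concentration in terms of the total influence}

The total influence of a formula can be much smaller than its width or the
logarithm of its size. Combining (\ref{eq:read}) with Friedgut's theorem
removes both of these parameters.

\begin{theorem}\label{thm:influence}
Let $k\ge4$ and $0<\epsilon\le1/2$. Every DNF $f$ of read at most $k$ is
$\epsilon$-concentrated on
$$2^{O\left((I_f/\epsilon^2+\log k\,\log\log k)\log(1/\epsilon)\right)}$$
coefficients.
\end{theorem}

\begin{proof}
Since $\Var[f]\le I_f$, we may assume that $I_f\ge\epsilon$. Put
$\eta=\epsilon^2/100$. By Theorem~\ref{thm:friedgut} there are a nonempty
set $J$ with $|J|\le e^{CI_f/\eta}$ and a Boolean function $g$ of the
variables in $J$ such that $\Pr[f\ne g]\le\eta$. If
$\Pr[g=0]\le\sqrt\eta$, then $\Pr[f=0]\le\epsilon$ and we are done. So
assume that $\Pr[g=0]>\sqrt\eta$.

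Let $h$ be the disjunction of the terms that do not meet $J$. Then $h$ is
independent of $g$, and $h\le f$. Hence
$$\Pr[g=0]\,\Pr[h=1]\le\Pr[f\ne g]\le\eta,$$
so that $\Pr[h=1]\le\sqrt\eta$. At most $k|J|$ terms meet $J$. Put
$w=\lceil\log(k|J|/\eta)\rceil$, and let $f_1$ be the disjunction of the
terms of width at most $w$. Then
$$\Pr[f\ne f_1]\le\Pr[h=1]+k|J|2^{-w}\le2\sqrt\eta\le\epsilon/4 .$$
As $I_f\ge\epsilon$, we have $w=O(I_f/\epsilon^2+\log k)$. It remains to
apply (\ref{eq:read}) to $f_1$, with error $\epsilon/4\ge2^{-w}$.
\end{proof}

Thus for fixed $\epsilon$, the bound $2^{O(I_f)}$ predicted by the
entropy-influence conjecture holds for every DNF whose read satisfies
$\log k\,\log\log k=O(I_f)$.

\subsection{The range of the read}\label{sec:range}

A padding argument shows that a formula of read $k$ can encode an arbitrary
formula with $k$ terms. This explains why the factor $k^{O(\log\log k)}$ in
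Theorem~\ref{thm:read} has the same form as Mansour's bound.

\begin{proposition}\label{pro:padding}
Let $g$ be a DNF with $t$ terms, and let $a\ge1$ be an integer. There is a
DNF $f$ with $2^at$ terms and read at most $t$ with the following property.
If $f$ is $\epsilon$-concentrated on $M$ coefficients, then $g$ is
$15\epsilon$-concentrated on $M$ coefficients.
\end{proposition}

\begin{proof}
Let $f$ be the disjunction of $N=2^a$ copies of
$y_1\wedge\cdots\wedge y_a\wedge g(x)$ on disjoint sets of variables. Fix a
set $S$ of $x$-variables. In each copy, and for each nonempty set $R$ of
$y$-variables, the coefficient of $f$ at $R\cup S$ has absolute value
$$\Big(1-\frac{\Ex[g]}N\Big)^{N-1}\frac{|\widehat g(S)|}{N}\ge\frac{|\widehat g(S)|}{eN}.$$
These $N(N-1)$ sets carry weight at least $\widehat g(S)^2/15$, and
different sets $S$ give disjoint collections. Suppose that $f$ is
$\epsilon$-concentrated on $\cF$. Then $g$ is $15\epsilon$-concentrated on
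the family of those $S$ whose collection meets $\cF$, and there are at most
$|\cF|$ of them.
\end{proof}

Suppose that, for each fixed $\epsilon$, the bound $s^{O(1)}$ were known for
all formulas of read at most $s^{\omega(s)/\log\log s}$, where
$\omega(s)\to\infty$. Apply Proposition~\ref{pro:padding} with
$a=\lceil b^{-1}\log t\,\log\log t\rceil$, where $b$ is an arbitrarily large
constant. For large $t$ the formula $f$ has read in this range, so $g$ is
$15\epsilon$-concentrated on $t^{O(1+b^{-1}\log\log t)}$ coefficients. Every
DNF with $t$ terms would then be concentrated on $t^{o(\log\log t)}$
coefficients, which is not known.

In the same way, for any fixed $c>0$, the bound $s^{O(1)}$ for formulas of
read at most $s^c$ would imply the bound $s^{O(1)}$ for all formulas.

\end{document}
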